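\documentclass[12pt]{report}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{Cor}{Corollary}[chapter]
\newtheorem{Lemma}{Lemma}[chapter]
\newtheorem{proposition}{Proposition}[chapter]
\newtheorem*{SSP}{Short Sum Problem}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[chapter]

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\av}{av}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\St}{{\rm St}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
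\newcommand{\om}{\omega}
\newcommand{\GG}{\Gamma}
\newcommand{\lfi}{\lambda_\phi}
\newcommand{\lpsi}{\lambda_\psi}
\newcommand{\bs}{\backslash}

\title{Twists of Cusp Forms\\ at the Fourth Root of the Conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper extends Burgess's theorem on short character sums from $\GL_1$ to
$\GL_2$.

Let $\phi$ be a fixed holomorphic or Maass newform of any level and nebentypus,
and let $\chi$ be a primitive character of cube-free conductor $q$, for instance a
prime. We prove that $\sum_{n\leq X}\lfi(n)\chi(n)$ has power saving cancellation
as soon as $X\geq q^{1/2+\eta}$, that is, from the fourth root of the conductor of
$\phi\otimes\chi$. The previous range was $X\geq q^{3/4+\eta}$ in general and
$X\geq q^{2/3+\eta}$ in special cases. For the Rankin--Selberg sums
$\sum_{n\leq X}\lfi(n)\lpsi(n)\chi(n)$ we also reach the fourth root of the
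conductor, $X\geq q^{1+\eta}$.

The proof unfolds the sums into an average of operators on the projective line
modulo $q$. We bound a high Schatten norm of this average by Deligne's theory of
weights, and we remove the few large singular values that remain by the spectral
gap of congruence subgroups.
\end{abstract}

\chapter{Introduction}

\section{Prologue}

The coefficients of an entire automorphic $L$-function are expected to oscillate
almost from the start. If the conductor is $C$, then the generalized Lindel\"of
hypothesis predicts cancellation among the first $C^\eta$ coefficients for every
$\eta>0$. The functional equation proves cancellation among the first
$C^{1/2+\eta}$, and the subconvexity problem asks for any exponent below $1/2$.
For Dirichlet characters Burgess \cite{Bu1,Bu2} went half of the way.

\begin{theorem}[Burgess]
Let $\chi$ be a primitive character of cube-free conductor $q>1$. For any integer
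$r\geq 1$ and any $\ep>0$,
\[\sum_{n\leq X}\chi(n)\ll_{r,\ep}X^{1-\frac1r}q^{\frac{r+1}{4r^2}+\ep}.\]
In particular, the sum has power saving cancellation for $X\geq q^{1/4+\eta}$.
\end{theorem}

This says more than the associated subconvex bound
$L(\frac12,\chi)\ll q^{3/16+\ep}$, which uses only $r=2$ and gives cancellation
only from $q^{3/8}$ on. The zero-free half-plane recently announced in \cite{OAI}
implies cancellation in still shorter character sums, but no such half-plane is
known for a general cusp form.

\section{Length of a twisted sum}

Fix a primitive holomorphic or Maass cusp form $\phi$ with normalized Hecke
eigenvalues $\lfi(n)$, and let $\chi$ be primitive modulo $q$. The $L$-function
\[L(s,\phi\otimes\chi)=\sum_{n=1}^\infty\frac{\lfi(n)\chi(n)}{n^s}\]
has conductor about $q^2$, so Burgess's exponent corresponds to the length
$q^{1/2}$.

\begin{SSP}
Show that for any $\eta>0$ there is a $\delta>0$ such that
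\begin{equation}\label{problem}
\sum_{n\leq X}\lfi(n)\chi(n)\ll_{\phi,\eta}Xq^{-\delta},\qquad X\geq q^{1/2+\eta}.
\end{equation}
\end{SSP}

A bound $q^{\alpha+\ep}$ on the critical line gives (\ref{problem}) with $2\alpha$
in place of $1/2$. In this way Duke, Friedlander and Iwaniec \cite{DFI} reached
$10/11$ for holomorphic forms of full level, and Harcos \cite[Chapter~4]{Ha}
reached $17/18$ for all $\phi$. The work of Bykovski\u\i\ \cite{By} and of Blomer
and Harcos \cite{BH1} gives $3/4$. The exponent $2/3$ was obtained for forms of
full level by Conrey and Iwaniec \cite{CI} when $\chi$ is real, and by Ghosh
\cite{Gh1} when $q$ is prime. For high powers of a fixed prime, where differencing
is available, Blomer and Mili\'cevi\'c \cite{BM} reached $2/3$, and Ghosh and
Mallesham \cite{GM} went somewhat below it. To deduce (\ref{problem}) from the
critical line one would need $\alpha=1/4$, far beyond the Weyl exponent $1/3$.

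The Rankin--Selberg coefficients $\lfi(n)\lpsi(n)\chi(n)$ belong to an
$L$-function of conductor about $q^4$. For prime $q$ the subconvex bounds of
\cite{HM,Gh2} give cancellation only from lengths close to $q^2$.

In Chapter~\ref{twists} we shall reach the fourth root of the conductor in both
families, for the same moduli as in Burgess's theorem. For cube-free $q$ and
$0<\eta\leq1/2$ we obtain (Corollary~\ref{CorMain})
\begin{alignat*}{2}
\sum_{n\leq X}\lfi(n)\chi(n)&\ll_{\phi,\eta}Xq^{-\eta^2/100},
&\qquad X&\geq q^{1/2+\eta};\\
\sum_{n\leq X}\lfi(n)\lpsi(n)\chi(n)&\ll_{\phi,\psi,\eta}Xq^{-\eta^2/100},
&\qquad X&\geq q^{1+2\eta}.
\end{alignat*}
These follow from inequalities with a free parameter $r$
(Theorem~\ref{ThSums}), and from new bounds for the $L$-functions in the right
part of the critical strip (Theorem~\ref{ThL}). We do not improve the known bounds
for $L(\frac12,\phi\otimes\chi)$.

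\section{Twisting operators and high moments}

Twisting by $\chi$ is a convolution with $\bar\chi$ over the translations by
$h/q$. We regard it as an operator $T$ on functions on $\PP^1(\ZZ/q\ZZ)$, the set
which indexes the Hecke neighbours of a lattice. As $T$ commutes with
translations, its conjugates $T_v$ under the modular group are indexed by primitive
vectors $v\in\ZZ^2$. The Rankin--Selberg method then expresses
$\sum_{n\asymp X}\lfi(n)\lpsi(n)\chi(n)$ through an average of about $X/q$ of
these operators. When $X=q^{1+\eta}$, we have to find cancellation among only
$q^\eta$ operators of norm $1$ on a space of dimension about $q$.

In Chapter~\ref{operators} we follow Burgess in taking a high moment, which here
means a Schatten norm. Weil's bound for a product of shifted characters is replaced
by the bound $O(1)$ for the trace of a product
$T_{v_1}T_{v_2}^*T_{v_3}\cdots$ (Proposition~\ref{PropTrace}). The projective line
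plays a related role in \cite{By} and in the work of Fouvry, Kowalski and Michel
\cite{FKM}. Schatten norms in the same representation were applied to bilinear
forms with Kloosterman sums by Pascadi \cite{Pa} and by Blomer and Pascadi
\cite{BP}. In those papers the operators being multiplied are elements of
$\SL_2(\ZZ/q\ZZ)$, which our $T_v$ are not.

\section{Twisting operators and spectral theory}

Even the best possible bound for the individual traces does not show that the
average of the $T_v$ is small. It only shows that very few singular values are
large, and our cusp forms might lie in exactly these directions. We exclude this
in Chapter~\ref{horocycles}. We use only a part of the available length $X/q$ to
form the average, and we spend the rest on the geodesic flow. The large singular
values make up an operator of small Hilbert--Schmidt norm, and in that norm the
flow is mixing at a rate independent of $q$.

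The passage from closed horocycles to the flow is the thickening argument of
Margulis \cite{Ma}. Bounding periods by quantitative mixing is an idea of Venkatesh
\cite{Ve}, and playing a trace estimate against a multiplicity goes back to Sarnak
and Xue \cite{SX}. No amplifier and no shifted convolution sums are needed.

Throughout, $e(x)=e^{2\pi ix}$, the small number $\ep>0$ may change from line to
line, and implied constants may depend on $\ep$. We fix an integer $r\geq2$ and put
\begin{equation}\label{kappa}
m=2r+2,\qquad\theta=\frac{7}{64},\qquad
\ka=\frac{1-2\theta}{m}=\frac{25}{64(r+1)}.
\end{equation}

\chapter{Twisting operators and high moments}\label{operators}

\section{Overview}

Let $\chi$ be a primitive character modulo $q>1$, and let $\tau(\bar\chi)$ be the
Gauss sum of $\bar\chi$. Let $\VV$ be the space of functions on
$\PP^1(\ZZ/q\ZZ)$ with the inner product $q^{-1}\sum_xF(x)\overline{F'(x)}$.
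Points are represented by primitive row vectors, and $\SL_2(\ZZ/q\ZZ)$ acts
unitarily by $(\rho(\gamma)F)(x)=F(x\gamma)$. We write $[x,y]=x_1y_2-x_2y_1$. To a
primitive vector $v$ we attach the operator
\begin{equation}\label{kernel}
(T_vF)(x)=\sum_yT_v(x,y)F(y),\qquad
T_v(x,y)=\frac{\bar\chi([x,y])\,\chi([x,v])\,\chi([y,v])}{\tau(\bar\chi)}.
\end{equation}
The kernel does not depend on the representatives of $x$ and $y$, and
\begin{equation}\label{conj}
T_{v\gamma}=\rho(\gamma)^{-1}T_v\,\rho(\gamma).
\end{equation}
For $\ee=(0,1)$ we have
\begin{equation}\label{Te}
(T_\ee F)(1:b)=\frac1{\tau(\bar\chi)}\sum_{h\bmod q}\bar\chi(h)F(1:b+h),
\end{equation}
and $T_\ee F$ vanishes at the remaining points. Thus $T_\ee$ multiplies the
function $e(nb/q)$ by $\chi(n)$, and every $T_v$ has norm $1$ and rank at most $q$.
Moreover,
\begin{equation}\label{meanzero}
\sum_{\gamma\in\SL_2(\ZZ/q\ZZ)}T_{v\gamma}=0.
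\end{equation}
Indeed, the kernel vanishes unless $[x,y]$ is a unit. In that case $[x,v]$ and
$[y,v]$ are coordinates on $(\ZZ/q\ZZ)^2$, and $\chi$ has mean zero.

We denote by $\|A\|_p$ the Schatten norm of an operator $A$, that is, the
$\ell^p$-norm of its singular values. The case $p=2$ is the Hilbert--Schmidt norm.

\begin{theorem}\label{ThSchatten}
Suppose that $q$ is cube-free. Let $S$ be a set of primitive vectors of $\ZZ^2$
lying in an ellipse of area $Z\geq1$ centered at the origin, and let
$|\alpha_v|\leq1$. Then
\[\Bigl\|\sum_{v\in S}\alpha_vT_v\Bigr\|_m\ll
q^\ep Z\left(1+\frac{q}{Z^r}\right)^{1/m}.\]
The implied constant depends on $r$ and $\ep$ alone.
\end{theorem}

The theorem rests on an estimate for the traces
\[t(v_1,\dots,v_m)=\tr\bigl(T_{v_1}T_{v_2}^*\cdots T_{v_{m-1}}T_{v_m}^*\bigr).\]
We call an index $i$ \emph{isolated modulo $p$} if $p\nmid[v_i,v_j]$ for all
$j\neq i$.

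\begin{proposition}\label{PropTrace}
Let $q=p$ or $q=p^2$, where $p$ is an odd prime. If at least three indices are
isolated modulo $p$, then $t(v_1,\dots,v_m)\ll_m1$.
\end{proposition}

\begin{Remark}
For $q=p$ this is square-root cancellation in a character sum with $m$ variables.
A bound outside an unspecified hypersurface would be of no use, because $S$ is far
too small to equidistribute modulo $p$.
\end{Remark}

We deduce the theorem from the proposition in Section~\ref{counting}. The
proposition is proved for $q=p^2$ in Section~\ref{squares}, and for $q=p$ in
Sections~\ref{primes} and \ref{meansquare}.

\section{Counting degenerate tuples}\label{counting}

We shall use that a planar lattice of covolume $d$ has
\begin{equation}\label{primitive}
\ll1+Z/d
\end{equation}
primitive vectors in an ellipse of area $Z$ centered at the origin. Indeed, either
the lattice points of the ellipse are collinear and at most two are primitive, or
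they span the plane and their number is $\ll Z/d$.

The $m$-th power of the norm in Theorem~\ref{ThSchatten} is at most
$\sum|t(v_1,\dots,v_m)|$, the sum being over $S^m$. For each tuple let $d$ be the
product of the odd primes $p\mid q$ modulo which at most two indices are isolated.
By the Chinese remainder theorem, $T_v$ is the tensor product of the corresponding
operators modulo the prime powers $p^a\,\|\,q$, up to a factor of modulus $1$. We
apply the trivial bound $p^a$ for $p\mid2d$ and Proposition~\ref{PropTrace} for the
other primes. This gives
\[t(v_1,\dots,v_m)\ll q^\ep\min(d^2,q).\]

Let us count the tuples with a given $d$. For $p\mid d$ the vectors occupy at most
$2+(m-2)/2=r+2$ points of $\PP^1(\FF_p)$. Hence there are at least $r$ indices $i$
such that $p\mid[v_i,v_j]$ for some $j<i$. We record, for every $p\mid d$, these
indices $i$ together with one admissible $j$ for each. There are $\ll q^\ep$
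possible records. Fix one, and let $d_i\mid d$ be the product of the primes for
which $i$ is recorded, so that $\prod_id_i\geq d^r$. Once $v_1,\dots,v_{i-1}$ are
chosen, $v_i$ is a primitive vector in a given sublattice of index $d_i$. By
(\ref{primitive}), the number of tuples with this record is
\[\ll\prod_{i=1}^m\left(1+\frac Z{d_i}\right)
\ll Z^m\prod_{i=1}^m\min(d_i,Z)^{-1}\leq Z^m\min(d,Z)^{-r}.\]
The last step is clear for $d\leq Z$, while for $d>Z$ it follows from
$\min(d_i,Z)\geq d_i^{\log Z/\log d}$. As $r\geq2$, we conclude that
\[\sum_{S^m}|t(v_1,\dots,v_m)|\ll
q^\ep Z^m\sum_{d\mid q}\frac{\min(d^2,q)}{\min(d,Z)^r}
\ll q^\ep Z^m\left(1+\frac q{Z^r}\right).\]
This reduces Theorem~\ref{ThSchatten} to Proposition~\ref{PropTrace}.

\section{Squares of primes}\label{squares}

Let $q=p^2$, and define $\beta\in\FF_p^\times$ by $\chi(1+pu)=e(\beta u/p)$. We
shall see that the $T_v$ are simultaneously monomial.

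Let $\nu$ run through representatives of the two square classes of
$\FF_p^\times$. For nonzero $z\in\FF_p^2$ choose a lift $\tilde z$ modulo $p^2$.
Define $E_{\nu,z}(y)=e(\nu[\tilde z,y]/p^2)$ if the point $y$ is represented by a
vector $y\equiv z\pmod p$, and $E_{\nu,z}(y)=0$ if it has no such representative.
The line spanned by $E_{\nu,z}$ depends only on $\nu$ and $\pm z$. For
$\tilde z=c\,(1,b)$ we have
\[E_{\nu,z}(1:b+pu)=e(\nu c^2u/p).\]
Thus we obtain each nontrivial additive character on each fiber of
$\PP^1(\ZZ/p^2\ZZ)\to\PP^1(\FF_p)$ exactly once. These lines, together with the
space of functions constant on the fibers, form an orthogonal decomposition of
$\VV$.

By (\ref{Te}), the operator $T_\ee$ kills the functions constant on the fibers, and
also the $E_{\nu,z}$ with $[z,\ee]=0$. For $\tilde z=c\,(1,b)$ the function
$T_\ee E_{\nu,z}$ vanishes at $(1:x)$ when $x\equiv b\pmod p$, and otherwise
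\[(T_\ee E_{\nu,z})(1:x)=\frac{\bar\chi(b-x)}{\tau(\bar\chi)}
\sum_{u\bmod p}e\left(\frac{\bigl(\nu c^2-\beta(b-x)^{-1}\bigr)u}{p}\right).\]
This is supported on the fiber $b-x\equiv\beta/(\nu c^2)\pmod p$, where it gets
multiplied by $e(\nu c^2u/p)$ under $x\mapsto x+pu$. Using (\ref{conj}), we infer
for every $v$ that $T_v$ maps the line of $(\nu,z)$ to the line of
\[\left(\nu,\ z-\frac\beta\nu\cdot\frac v{[z,v]}\right)\]
when $[z,v]\neq0$, and kills the rest of the decomposition. The adjoint does the
same with the opposite sign.

After rotating the product cyclically and renumbering, we see that
$|t(v_1,\dots,v_m)|$ is at most the number of pairs $(\nu,z_0)$ for which the
recursion
\begin{equation}\label{chain}
z_i=z_{i-1}+\frac{c_iv_i}{[z_{i-1},v_i]},\qquad i=1,\dots,m,
\end{equation}
is defined and ends with $z_m=\pm z_0$. Here the constants $c_i=\pm\beta/\nu$
alternate in sign, so that $\sum c_i=0$, and the index $1$ is isolated. The
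solutions $z_0$ form a locally closed subset of the plane, defined by polynomials
of degree $O_m(1)$. By B\'ezout's theorem it suffices to show that this set
contains no curve over $\overline\FF_p$.

Suppose it does. Then there is a nonconstant solution over the function field of
that curve. Put $w=[z_0,v_1]=[z_1,v_1]$. There is a place at which
\[|w|\leq1\qquad\text{and}\qquad\max(|z_0|,|z_1|)>1:\]
take a zero of $w$ if $w$ is nonconstant, and a pole of $z_0$ otherwise. In what
follows $O(\cdot)$ refers to this place. One of $z_1$ and $z_m=\pm z_0$ has the
form $sv_1+O(1)$ with $|s|>1$. For $i\geq2$ we have $[v_1,v_i]\neq0$ and
$[z_{i-1},v_i]=[z_i,v_i]$. Running (\ref{chain}) forwards or backwards, we find
that all of $z_1,\dots,z_m$ equal $sv_1+O(1)$, and that
\[z_i-z_{i-1}=\frac{c_iv_i}{s[v_1,v_i]}+O(s^{-2}),\qquad 2\leq i\leq m.\]
Therefore
\[[z_m-z_1,v_1]=-\frac1s\sum_{i\geq2}c_i+O(s^{-2})=\frac{c_1}s+O(s^{-2}).\]
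If $z_m=z_0$, then the left hand side is zero, a contradiction. If $z_m=-z_0$, then
the left hand side is $-2w$. In that case $c_1v_1/w=z_1+z_m=2sv_1+O(1)$, so that
$2w=c_1/s+O(s^{-2})$. This is again a contradiction, because $p$ is odd.\qed

\section{Prime moduli}\label{primes}

Let $q=p$. For any finite extension $k/\FF_p$ with $Q$ elements, formula
(\ref{kernel}) with the character $\chi_k=\chi\circ N_{k/\FF_p}$ defines operators
$T_v$ of norm $1$ on the functions on $\PP^1(k)$. Let $t_k$ denote the
corresponding traces. We determine the weights of $t_k$ from a mean square, a
method familiar from the work of Deligne \cite{SGA} and Hooley \cite{Ho}.

\begin{Lemma}\label{LemMean}
If three of the vectors $v_i$ run independently through $k^2\setminus\{0\}$ and the
others are fixed, then the average of $|t_k(v_1,\dots,v_m)|^2$ is at most
$(2^{-1/2}+o(1))Q$ as $Q\to\infty$.
\end{Lemma}

We prove the lemma in the next section. What matters is that the constant is less
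than $1$.

Choose three isolated indices and keep the other vectors fixed. Let
$B\subset\mathbb{A}^6_{\FF_p}$ be the open set of all choices of the three vectors
for which these indices remain isolated. Our given tuple is a point of $B(\FF_p)$.
Over $B$, the vectors $v_i$ define a constant number $h\geq3$ of disjoint sections
of $\PP^1$, which we call the marked points. With $x_0=x_m$, put
\[R=\prod_{i=1}^m
\left(\frac{[x_{i-1},v_i]\,[x_i,v_i]}{[x_{i-1},x_i]}\right)^{(-1)^{i-1}}.\]
This is an invertible function on the open set $U\subset B\times(\PP^1)^m$ where
none of the brackets vanishes. By (\ref{kernel}), for $b\in B(k)$,
\begin{equation}\label{Sk}
Q^{m/2}t_k(b)=\pm\Sigma_k(b),\qquad
\Sigma_k(b)=\sum_{x\in U_b(k)}\chi_k\bigl(R(b,x)\bigr).
\end{equation}

\begin{Lemma}\label{LemLisse}
There are pairwise non-isomorphic irreducible lisse
$\overline{\mathbb{Q}}_\ell$-sheaves $\cG_j$ on $B$, each pure of integral weight,
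and nonzero integers $n_j$ with $\sum_j|n_j|\operatorname{rank}\cG_j\ll_m1$, such
that for all $k$ and all $b\in B(k)$,
\[\Sigma_k(b)=\sum_jn_j\tr({\rm Frob}_{k,b}\mid\cG_j).\]
\end{Lemma}

\noindent\emph{Proof.} We stratify $U$ according to all coincidences among the
$x_i$ and the marked points. There are $O_m(1)$ strata. Each stratum
$\pi:U'\to B$ is the space of $s\leq m$ distinct points of $\PP^1$ avoiding the
marked points. Hence it is the pullback of $M_{0,h+s}\to M_{0,h}$ along
$B\to M_{0,h}$. Over $M_{0,h}$, Knudsen's compactification $\overline M_{0,h+s}$
\cite{Kn} is smooth and proper, and its boundary is a relative divisor with normal
crossings. The Kummer sheaf $\cL=\cL_{\chi(R)}$ is lisse on $U'$. Its monodromy has
order prime to $p$, so it is tamely ramified along the boundary. In this situation
all the sheaves $R^i\pi_!\cL$ are lisse on $B$ (see Illusie's appendix to
``Th\'eor\`emes de finitude'' in \cite{SGA}, or \cite[4.7.1]{Ka1}). By Deligne
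\cite[3.3.1 and 3.4.1]{De}, their irreducible constituents are pure of integral
weight.

If we move a marked point to infinity, a geometric fiber of $\pi$ becomes the
complement of $O_m(1)$ hyperplanes in $\mathbb{A}^s$, and $\cL$ becomes a tensor
product of Kummer sheaves of the defining linear forms. The sum of the Betti
numbers is therefore $O_m(1)$, uniformly in $p$ and $\chi$
\cite[Theorem~12]{Ka3}. The lemma follows from the Grothendieck trace formula on
writing the sum of $\sum_i(-1)^iR^i\pi_!\cL$ over the strata in terms of
irreducible sheaves.\qed

\medskip

Let $w$ be the largest weight among the $\cG_j$; if there are none, we have nothing
to prove. We apply the trace formula and Deligne's bound on the smooth and
geometrically connected variety $B$. For $Q=p^n$ and $n\to\infty$ they give
\begin{equation}\label{weights}
Q^{-6-w}\sum_{b\in B(k)}|\Sigma_k(b)|^2
=\sum_{i,j}n_in_j\tr({\rm Frob}^n\mid W_{ij})+o(1).
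\end{equation}
Here $i$ and $j$ run through the constituents of weight $w$, and $W_{ij}$ is the
space of geometric coinvariants of $\cG_i\otimes\cG_j^\vee$. This tensor product is
semisimple and pure of weight $0$. Hence Frobenius acts semisimply on $W_{ij}$ with
eigenvalues of modulus $1$. By Schur's lemma, the eigenvalue $1$ occurs once if
$i=j$ and not at all otherwise. It follows that the Ces\`aro means in $n$ of the
right hand side of (\ref{weights}) tend to $\sum_jn_j^2\geq1$.

If $w\geq m+1$, then (\ref{Sk}) and Lemma~\ref{LemMean} bound the left hand side by
$2^{-1/2}+o(1)$, which is impossible. Thus $w\leq m$, and Lemma~\ref{LemLisse}
yields $\Sigma_{\FF_p}(b)\ll_mp^{m/2}$ at every point of $B(\FF_p)$. By (\ref{Sk}),
this is the assertion of Proposition~\ref{PropTrace}.\qed

\section{Bounds for the mean square}\label{meansquare}

It remains to prove Lemma~\ref{LemMean}. We write $\chi$ for $\chi_k$, we let a bar
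denote complex conjugation of kernels, and we put
\[\cP=\av_{v\in k^2\setminus\{0\}}T_v\otimes\overline{T_v}.\]
As $|\tr A|^2=\tr(A\otimes\bar A)$, the average in the lemma is the trace of a
product of three factors $\cP$ or $\cP^*$ and some operators of norm $1$. By
H\"older's inequality, it is at most $\|\cP\|_3^3$.

For $g\in\GL_2(k)$ we have $T_{vg}(xg,yg)=\chi(\det g)T_v(x,y)$, so $\cP$ commutes
with $\PGL_2(k)$. Both $T_v$ and $T_v^*$ kill the constants, so $\cP$ is supported
on $\St\otimes\St$, where the Steinberg representation $\St$ consists of the
functions of mean zero. The representation $\St\otimes\St$ is multiplicity free.
Indeed, adding one copy of $\St$ to it gives the functions on ordered pairs of
distinct points, that is, the representation induced from the diagonal torus. The
space of vectors fixed by this torus has dimension $2$ in $\St$, and at most $1$ in
every other irreducible representation. Apart from the trivial representation, the
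constituents $\pi$ of $\St\otimes\St$ have dimension $d_\pi\geq Q-1$.

Consequently, $\cP$ acts on each $\pi$ by a scalar $\si_\pi$, and the involution
$\Theta$ exchanging the two tensor factors acts by a sign $\ep_\pi$. We claim that
\begin{equation}\label{twosums}
\sum_\pi d_\pi|\si_\pi|^2\leq Q,\qquad
\sum_\pi\ep_\pi d_\pi|\si_\pi|^2\ll Q^{1/2}.
\end{equation}
Granting this, the constituents of either sign contribute at most
$Q/2+O(Q^{1/2})$ to the first sum. Hence $|\si_\pi|^2\leq1/2+o(1)$ for every
nontrivial $\pi$, and
\[\|\cP\|_3^3=\sum_\pi d_\pi|\si_\pi|^3\leq1+(2^{-1/2}+o(1))Q,\]
as required.

The first sum in (\ref{twosums}) equals $\av_{v,w}|\tr(T_vT_w^*)|^2$. The
proportional pairs have density $1/(Q+1)$, and for them the trace has modulus
$Q-1$. For the other pairs $\xi(x)=\chi([x,v])\bar\chi([x,w])$ has mean zero, so
\[\tr(T_vT_w^*)=\frac1Q\sum_{x\neq y}\xi(x)\xi(y)=-\frac1Q\sum_x\xi(x)^2\]
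has modulus at most $1$. The average is at most $(Q-1)^2/(Q+1)+1\leq Q$.

As $\overline{T_v}=\chi(-1)T_v^*$, the second sum in (\ref{twosums}) equals
\[\tr(\Theta\cP^*\cP)=\av_{v,w}\tr\bigl(T_w^*T_vT_wT_v^*\bigr).\]
The proportional pairs contribute $O(1)$. For the other pairs we may assume, by the
action of $\GL_2(k)$, that $v=(0,1)$ and $w=(1,0)$. We use the orthogonal basis
consisting of the point masses at $0$ and $\infty$ and the characters $\om$ of
$k^\times$. Apart from $O(1)$ characters, (\ref{kernel}) gives
\[T_v\om=j(\om)\,\om\bar\chi,\qquad T_w\om=j(\om\chi)\,\om\chi,\]
where
\[j(\om)=\frac1{\tau(\bar\chi)}\sum_{u\in k}\om(u)\bar\chi(u-1)
=\chi(-1)\frac{\tau(\om)}{\tau(\om\bar\chi)}\]
has modulus $1$. The adjoints act by the inverse rules. Therefore $\om\bar\chi$ is
an eigenvector of $T_w^*T_vT_wT_v^*$ with eigenvalue $j(\om\chi)^2j(\om)^{-2}$, and
the trace is
\[Q^{-4}\sum_\om\tau(\om\chi)^2\,\tau(\om\bar\chi)^2\,\overline{\tau(\om)}^{\,4}+O(1).\]
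Opening the Gauss sums, the sum over $\om$ becomes $Q-1$ times
\[\sum_{\substack{x_i,y_i\in k^\times\\x_1x_2x_3x_4=y_1y_2y_3y_4}}
\chi(x_1x_2)\bar\chi(x_3x_4)\,
e\left(\frac{\tr_{k/\FF_p}\sum_i(x_i-y_i)}p\right).\]
This is a hypergeometric sum of type $(4,4)$, and its two lists of characters
$(\chi,\chi,\bar\chi,\bar\chi)$ and $(1,1,1,1)$ are disjoint. By Katz
\cite[Theorem~8.4.2]{Ka2} it is, up to sign, a Frobenius trace on a middle
extension sheaf of rank $4$ and weight $7$. Its modulus is therefore at most
$4Q^{7/2}$, and (\ref{twosums}) follows.

This proves Lemma~\ref{LemMean}, and with it Theorem~\ref{ThSchatten}.\qed

\chapter{Twisting operators and spectral theory}\label{horocycles}

\section{Overview}

We shall show that a function on a congruence quotient does not correlate with the
twist of another one along closed horocycles slightly longer than $q$. Let
$G=\SL_2(\RR)$ and $\GG=\GG_1(D)$, let $k(\vartheta)$ be the rotation by
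$\vartheta$, and put
\[n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad
n^-(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix}.\]
For a smooth function $f$ on $\GG\bs G$, let $\cS_p(f)$ be the sum of the
$L^p$-norms of $f$ and of its first derivatives along a fixed basis of left
invariant vector fields. The twist
\[f^\chi(g)=\frac1{\tau(\bar\chi)}\sum_{h\bmod q}\bar\chi(h)f\bigl(n(h/q)g\bigr)\]
multiplies the coefficient of $e(nx)$ in $x\mapsto f(n(x)g)$ by $\chi(n)$.

\begin{theorem}\label{ThHoro}
Let $\chi$ be a primitive character of cube-free conductor $q>1$ prime to $D$. Let
$f_1$ and $f_2$ be smooth functions on $\GG\bs G$, and let $w$ be a smooth function
supported in $[1,2]$. Then for $X\geq q^{1+1/r}$ the integral
\[I=\int_0^\infty\!\!\int_0^1\bigl(f_1^\chi\,\overline{f_2}\bigr)
\bigl(n(x)a(y)\bigr)\,w(Xy)\,dx\,\frac{dy}y\]
satisfies
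\[I\ll X^\ep\left(\frac{q^{1+1/r}}X\right)^{\ka}
\cS_\infty(f_1)\,\cS_2(f_2)\,\|w\|_{C^2}.\]
The implied constant depends on $D$, $r$ and $\ep$ alone.
\end{theorem}

\begin{Remark}
The functions need not be eigenfunctions of the Laplacian or of the Hecke
operators.
\end{Remark}

In Section~\ref{unfold} we turn $I$ into a matrix coefficient of the geodesic flow
between operator-valued functions. In Section~\ref{mixing} we estimate such matrix
coefficients in terms of a Schatten norm. We may assume that
$\cS_\infty(f_1)=\cS_2(f_2)=\|w\|_{C^2}=1$.

\section{Unfolding}\label{unfold}

As $(q,D)=1$, the group $\GG$ maps onto $\SL_2(\ZZ/q\ZZ)$. Let $\GG'\subset\GG$ be
the subgroup whose upper right entries are divisible by $q$. The top row identifies
$\GG'\bs\GG$ with $\PP^1(\ZZ/q\ZZ)$, and $a(1/q)\GG'a(q)\subset\GG$. Choosing
$\gamma_x\in\GG$ with top row $x$, we can therefore define $F_1,F_2:G\to\VV$ by
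\[F_i(g)(x)=f_i\bigl(a(1/q)\gamma_xg\bigr).\]
These functions satisfy $F_i(\gamma g)=\rho(\gamma)F_i(g)$ for $\gamma\in\GG$. The
groups $\GG'$ and $a(1/q)\GG'a(q)$ have the same index $\ll q^{1+\ep}$ in $\GG$.
With our normalization of the inner product on $\VV$ it follows that
\begin{equation}\label{norms}
\sup_g\|F_1(g)\|\ll q^\ep,\qquad\int_{\GG\bs G}\|F_2(g)\|^2\,dg\ll q^\ep,
\end{equation}
and the same bounds hold for the first derivatives.

Put $P(g)=\langle T_\ee F_1(g),F_2(g)\rangle$. By (\ref{conj}),
\begin{equation}\label{Pgamma}
P(\gamma g)=\langle T_{\ee\gamma}F_1(g),F_2(g)\rangle,\qquad\gamma\in\GG.
\end{equation}
In particular, $P$ is left invariant under $\GG_\infty=n(\ZZ)$, the stabilizer of
$\ee$. We can take $\gamma_{(1:b)}=n(b)$, so (\ref{Te}) gives
\[P\bigl(n(x)a(y)\bigr)=\frac1q\sum_{b\bmod q}\bigl(f_1^\chi\,\overline{f_2}\bigr)
\left(n\Bigl(\frac{x+b}q\Bigr)a\Bigl(\frac yq\Bigr)\right).\]
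We factor the available length as
\[\frac Xq=ZY,\qquad Z=q^{1/r},\qquad Y\geq1,\]
and abbreviate $a=a(1/Y)$. A change of variables then yields
\[I=\int_0^\infty\!\!\int_0^1P\bigl(n(x)a(y)a\bigr)\,w(Zy)\,dx\,\frac{dy}y.\]

We now thicken this integral. Fix a smooth function $w_1\geq0$ of integral $1$
supported in $[-1,1]$, and define
\[H(\xi_1,\xi_2)=\xi_2^{-2}\,w(\xi_2^{-2})\,w_1(\xi_1/\xi_2),\qquad\xi_2>0,\]
with $H=0$ elsewhere. Then $H$ is supported in the disc $|\xi|^2\leq2$, and
$\|H\|_{C^2}\ll1$. For $g=n(x)a(y)n^-(u)$ the Haar measure is
$dg=y^{-2}\,dx\,dy\,du$, the bottom row is $\ee g=y^{-1/2}(u,1)$, and
$ga=n(x)a(y)a\,n^-(u/Y)$. Hence
\begin{align*}
I'&:=\frac1Z\int_{\GG_\infty\bs G}P(ga)\,H\bigl(Z^{-1/2}\ee g\bigr)\,dg\\
&\phantom{:}=\int_{-1}^1\int_0^\infty\!\!\int_0^1
P\bigl(n(x)a(y)a\,n^-(u/Y)\bigr)\,w(Zy)\,w_1(u)\,dx\,\frac{dy}y\,du.
\end{align*}
Let $\partial$ be the derivative along $n^-$. The fundamental theorem of calculus
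in the variable $u$ shows that
\[I-I'\ll\frac1{YZ}\int_{\substack{g\in\GG_\infty\bs G\\|\ee g|^2\leq2Z}}
|(\partial P)(ga)|\,dg.\]
We fold this integral to $\GG\bs G$. For each $g$ there are $\ll Z$ primitive
vectors $v$ with $|vg|^2\leq2Z$, by (\ref{primitive}). Hence (\ref{Pgamma}) and
(\ref{norms}) give
\begin{equation}\label{thick}
I-I'\ll q^\ep Y^{-1}.
\end{equation}

Folding $I'$ in the same way, we obtain
\[I'=\int_{\GG\bs G}\bigl\langle M(g)F_1(ga),F_2(ga)\bigr\rangle\,dg,\qquad
M(g)=\frac1Z\sum_{v\in\ee\GG}H\bigl(Z^{-1/2}vg\bigr)\,T_v.\]
We expand $H=\sum_{j\in\ZZ}H_j$, where
$H_j(\xi k(\vartheta))=e^{ij\vartheta}H_j(\xi)$. Each $H_j$ is supported in
$|\xi|^2\leq2$ and is $\ll(1+|j|)^{-2}$. Let $M_j$ be the corresponding component
of $M$. The vectors that occur in $M_j(g)$ lie in an ellipse of area $2\pi Z$, and
$Z^r=q$. Theorem~\ref{ThSchatten} therefore shows that, uniformly in $g$,
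\[\|M_j(g)\|_m\ll q^\ep(1+|j|)^{-2}.\]
In view of (\ref{thick}), Theorem~\ref{ThHoro} follows on applying the next
proposition to a suitable multiple of each $M_j$.

\begin{proposition}\label{PropMix}
Let $A$ be a continuous function on $G$ with values in the linear span of the
$T_v$. Suppose that $\|A(g)\|_m\leq1$ for all $g$, and that for some $j\in\ZZ$,
\begin{equation}\label{equiv}
A\bigl(\gamma gk(\vartheta)\bigr)
=e^{ij\vartheta}\rho(\gamma)A(g)\rho(\gamma)^{-1},\qquad\gamma\in\GG.
\end{equation}
Then, uniformly in $j$,
\[\int_{\GG\bs G}\bigl\langle A(g)F_1(ga),F_2(ga)\bigr\rangle\,dg
\ll q^\ep Y^{-\ka+\ep}.\]
\end{proposition}

\section{Removing the large singular values}\label{mixing}

We need the mixing of the geodesic flow in the following standard form. Give
$\GG(N)\bs G$ its invariant probability measure. If $u_1,u_2\in L^2(\GG(N)\bs G)$
are eigenvectors of the rotations and $u_1$ has mean zero, then
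\begin{equation}\label{decay}
\int u_1(g)\,\overline{u_2(ga)}\,dg\ll_\ep Y^{-1/2+\theta+\ep}\,\|u_1\|\,\|u_2\|,
\end{equation}
uniformly in $N$ and in the two weights. This combines the decay of matrix
coefficients (see \cite{CHH} and \cite[Section~9.1]{Ve}) with the bound
$1/4-\theta^2$ of Kim and Sarnak \cite{Ki} for the smallest positive eigenvalue of
a congruence subgroup. By Cauchy's inequality, (\ref{decay}) holds with the same
constant for functions with values in any finite-dimensional Hilbert space. We take
$N=Dq$ and the space $\End\VV$ with the Hilbert--Schmidt norm.

Every function satisfying (\ref{equiv}) is left invariant under $\GG(N)$, and we
write $\mu(\cdot)$ for its mean on $\GG(N)\bs G$. To compute $\mu(A)$, we integrate
over a fundamental domain for $\GG$ and then average the conjugates of the result
under $\rho(\GG)$. Hence $\mu(A)=0$ by (\ref{conj}) and (\ref{meanzero}).

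Let $\lambda>0$. We split $A(g)=A'(g)+A''(g)$ according as the singular values are
at most $\lambda$ or exceed $\lambda$. In other words,
$A'=A\cdot\mathbf{1}_{[0,\lambda^2]}(A^*A)$. Both parts are measurable and satisfy
(\ref{equiv}), and
\[\|A'(g)\|_\infty\leq\lambda,\qquad
\|A''(g)\|_2^2\leq\lambda^{2-m}\|A(g)\|_m^m\leq\lambda^{2-m}.\]
Since $\mu(A)=0$, we have
\[A=\bigl(A'-\mu(A')\bigr)+\bigl(A''-\mu(A'')\bigr).\]
The first summand has operator norm at most $2\lambda$ everywhere. By
(\ref{norms}), it contributes $\ll q^\ep\lambda$ to the integral.

Call the second summand $u_1$. It has mean zero and $L^2$-norm at most
$\lambda^{1-m/2}$. It also has weight $j$, because $\mu(A'')=0$ when $j\neq0$. Let
$u_2(g)$ be the rank one operator $F\mapsto\langle F,F_1(g)\rangle F_2(g)$, so that
\[\bigl\langle u_1(g)F_1(ga),F_2(ga)\bigr\rangle=\tr\bigl(u_1(g)\,u_2(ga)^*\bigr),
\qquad\|u_2(g)\|_2=\|F_1(g)\|\,\|F_2(g)\|.\]
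By (\ref{norms}), both $u_2$ and its derivative along the rotations have $L^2$-norm
$\ll q^\ep$. By the inequalities of Cauchy and Bessel, the $L^2$-norms of the
weight components of $u_2$ then have sum $\ll q^\ep$. We apply (\ref{decay}) to
each component. Altogether the integral in Proposition~\ref{PropMix} is
\[\ll q^\ep\left(\lambda+\lambda^{1-m/2}\,Y^{-1/2+\theta+\ep}\right).\]
The choice $\lambda=Y^{-(1-2\theta)/m}=Y^{-\ka}$ proves the proposition, and hence
Theorem~\ref{ThHoro}.\qed

\chapter{Twists of cusp forms: cancellation in short sums}\label{twists}

\section{Overview}

We shall now derive the results announced in the introduction. Let $\phi$ and
$\psi$ be primitive holomorphic or Maass cusp forms of any nebentypus, with levels
dividing $N$. They may coincide. Throughout this chapter $\chi$ is a primitive
character of cube-free conductor $q>N^2$, and $r\geq2$ is an arbitrary integer.
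Implied constants depend on $\phi$, $\psi$, $r$ and $\ep$.

\begin{theorem}\label{ThSums}
For any $X\geq1$,
\begin{align}
\sum_{n\leq X}\lfi(n)\chi(n)&\ll
Xq^\ep\left(\frac{q^{\frac12+\frac1{2r}}}X\right)^{\frac1{16(r+1)}},\label{sum1}\\
\sum_{n\leq X}\lfi(n)\lpsi(n)\chi(n)&\ll
Xq^\ep\left(\frac{q^{1+\frac1r}}X\right)^{\frac1{16(r+1)}}.\label{sum2}
\end{align}
\end{theorem}

For $0<\eta\leq1/2$ we can take $r=\lceil1/\eta\rceil$. Then $1/r\leq\eta$ and
$r+1\leq2/\eta$, and we obtain the following consequence.

\begin{Cor}\label{CorMain}
The sum in (\ref{sum1}) for $X\geq q^{1/2+\eta}$, and the sum in (\ref{sum2}) for
$X\geq q^{1+2\eta}$, are $\ll_{\phi,\psi,\eta}Xq^{-\eta^2/100}$.
\end{Cor}

The corollary is trivially true for the finitely many characters with $q\leq N^2$.
Theorem~\ref{ThSums} follows from bounds for $L(s,\phi\otimes\chi)$ and for
\[R(s)=\sum_{n=1}^\infty\frac{\lfi(n)\lpsi(n)\chi(n)}{n^s}.\]

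\begin{theorem}\label{ThL}
Let $\ka$ be given by (\ref{kappa}). Then $R(s)$ is holomorphic in
$\Re s>1-\ka$, and for $\si=\Re s\geq1-\ka+\ep$ we have
\begin{align*}
L(s,\phi\otimes\chi)&\ll|s|^{5/2}q^\ep
\left(1+q^{\left(\frac12+\frac1{2r}\right)(1-\si)}\right),\\
R(s)&\ll|s|^5q^\ep\left(1+q^{\left(1+\frac1r\right)(1-\si)}\right).
\end{align*}
\end{theorem}

\begin{Remark}
The convexity bounds are $q^{1-\si+\ep}$ and $q^{2(1-\si)+\ep}$. As $\si\to1$, the
theorem asymptotically halves both exponents.
\end{Remark}

\begin{Remark}
The value of $\theta$ affects the saving but not the range of cancellation.
Selberg's $\theta=1/4$ would give the same ranges.
\end{Remark}

We prove Theorem~\ref{ThL} in Sections~\ref{vectors} and \ref{dyadic}, and we
deduce Theorem~\ref{ThSums} in Section~\ref{sharp}. The bound for
$L(s,\phi\otimes\chi)$ arises by replacing $\psi$ with an Eisenstein series.

\section{Test functions}\label{vectors}

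The usual lift of $\phi$ to $\GG_1(N)\bs G$ is a function $f_\phi$ which is bounded
together with its derivatives. For $n\geq1$, the coefficient of $e(nx)$ in
$f_\phi(n(x)a(y))$ is $\lfi(n)n^{-1/2}W_1(ny)$, where $W_1$ is a nonzero
real-analytic function on $(0,\infty)$. Similarly, let $f_2$ be the lift of the
contragredient of $\psi$, with coefficients
$\overline{\lpsi(n)}\,n^{-1/2}W_2(ny)$.

We also allow $\lpsi(n)$ to be the divisor function $d(n)$. In that case $f_2$ is
the lift of the Eisenstein series for $\SL_2(\ZZ)$,
\[\sqrt y\,(\log y+c)+4\sqrt y\sum_{n=1}^\infty d(n)K_0(2\pi ny)\cos(2\pi nx),\]
where $c$ is a constant. This function is not square integrable. However, for
$X\geq2$ the horocycles at heights $1/X\leq y\leq2/X$ do not rise above height $X$
in the standard fundamental domain. When we apply Theorem~\ref{ThHoro} we can thus
cut $f_2$ off smoothly between the heights $X$ and $2X$ without changing the
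integral. After this modification $\cS_2(f_2)\ll X^\ep$.

As in \cite{BH2}, we replace $W_1$ by a weight of our choice. Fix a nonzero smooth
function $V\geq0$, supported in a compact subinterval of $(0,\infty)$ on which
$W_1W_2\neq0$. For $t\in\RR$ define a Schwartz function $K$ by
\[\int_\RR K(u)e(uy)\,du=\frac{V(y)y^{-it}}{W_1(y)\overline{W_2(y)}},\]
the right hand side being zero outside the support of $V$, and put
\[f_1(g)=\int_\RR K(u)f_\phi\bigl(gn(u)\bigr)\,du.\]
The adjoint action of $n(u)$ has norm $\ll1+u^2$. By Cauchy's inequality and
Plancherel's theorem,
\[\cS_\infty(f_1)\ll\int_\RR(1+u^2)|K(u)|\,du
\ll\bigl\|(1+|u|)^3K\bigr\|_{L^2}\ll(1+|t|)^3.\]
Since $n(x)a(y)n(u)=n(x+uy)a(y)$, Parseval's identity gives
\begin{equation}\label{J}
J(y):=\int_0^1\bigl(f_1^\chi\,\overline{f_2}\bigr)\bigl(n(x)a(y)\bigr)\,dx
=\sum_{n=1}^\infty\frac{\lfi(n)\lpsi(n)\chi(n)}n\,V(ny)(ny)^{-it}.
\end{equation}

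Finally, we remove the common factors of $q$ and $N$. Write $q=q_1q_2$ and
$\chi=\chi_1\chi_2$, where $q_1\mid N^2$ and $(q_2,N)=1$. Then $q_2>1$, and
$f_1^\chi=(f_1^{\chi_1})^{\chi_2}$. The function $f_1^{\chi_1}$ is invariant under
$\GG_1(Nq_1^2)$, and $\cS_\infty(f_1^{\chi_1})\ll\cS_\infty(f_1)$. Hence
Theorem~\ref{ThHoro} applies with $D=N^5$ and the character $\chi_2$. For any
smooth $w$ supported in $[1,2]$ and any $X\geq X_0:=q^{1+1/r}$ it yields
\begin{equation}\label{Jbound}
\int_0^\infty J(y)w(Xy)\frac{dy}y\ll
(1+|t|)^3\,\|w\|_{C^2}\,X^\ep\,(X_0/X)^\ka.
\end{equation}

\section{Dyadic decomposition}\label{dyadic}

We shall use the estimate of Rankin and Selberg \cite{Ra,Se},
\begin{equation}\label{RS}
\sum_{n\leq x}|\lfi(n)|^2=c_\phi x+O(x^{3/5+\ep}).
\end{equation}
Together with Cauchy's inequality, it shows that $J(y)\ll y^{-\ep}$. Moreover,
$J(y)$ vanishes for large $y$.

Fix a smooth $w_0$ supported in $[1,2]$ such that $\sum_Xw_0(Xy)=1$ for $y>0$,
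where $X$ runs through the integral powers of $\sqrt2$. By (\ref{J}), for
$\Re z>1$,
\begin{equation}\label{mellin}
R(z)\int_0^\infty V(y)y^{z-1-it}\frac{dy}y
=\sum_{X\gg1}X^{1-z}\int_0^\infty J(y)\,w_0(Xy)(Xy)^{z-1}\frac{dy}y.
\end{equation}
Suppose that $\si=\Re z$ lies in a fixed bounded subinterval of $[1/2,\infty)$. The
terms with $X<X_0$ are $\ll X^{1-\si+\ep}$. By (\ref{Jbound}), the other terms are
\[\ll(1+|t|)^3\,|z|^2\,X^{1-\si+\ep}\,(X_0/X)^\ka.\]
Hence the right hand side of (\ref{mellin}) converges locally uniformly in
$\Re z>1-\ka$. On the horizontal line $\Im z=t$ the integral on the left hand side
is positive. As $t$ is arbitrary, $R$ is holomorphic in this half-plane. Taking
$z=s=\si+it$ we obtain, for $1-\ka+2\ep\leq\si\leq2$,
\[R(s)\ll|s|^5X_0^{2\ep}\bigl(1+X_0^{1-\si}\bigr).\]
The range $\si>2$ is trivial, so this is the second bound of Theorem~\ref{ThL}.

The same bound holds when $\lpsi(n)=d(n)$. In that case a comparison of Euler
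factors shows that
\[L(s,\phi\otimes\chi)^2=L(2s,\om_\phi\chi^2)\,R(s),\]
where $\om_\phi$ is the nebentypus of $\phi$. The Dirichlet $L$-function is bounded
in our region, because $2(1-\ka)>3/2$. Taking square roots, we obtain the first
bound of Theorem~\ref{ThL}.\qed

\section{Optimizing parameters}\label{sharp}

Let $0<\Delta\leq1$. Choose a smooth function $W$ with values in $[0,1]$ which
equals $1$ on $[0,1]$, vanishes beyond $1+\Delta$, and satisfies
$W^{(j)}\ll_j\Delta^{-j}$. Its Mellin transform is
$\ll|s|^{-1}(1+\Delta|s|)^{-6}$ in the strip $1/2\leq\Re s\leq2$. We express the
sums weighted by $W(n/X)$ by Mellin inversion, move the contour to
$\Re s=1-\ka+\ep$, and apply Theorem~\ref{ThL}. The terms with
$X<n\leq(1+\Delta)X$ are removed by Cauchy's inequality and (\ref{RS}).

For (\ref{sum1}) we put $E=(q^{1/2+1/(2r)}/X)^\ka$. We may assume that $E\leq1$, as
otherwise the trivial bound $O(X)$ suffices. For $\Delta\geq1/X$ we get
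\[\sum_{n\leq X}\lfi(n)\chi(n)\ll
X^{1+\ep}\bigl(E\Delta^{-5/2}+\Delta^{1/2}\bigr),\]
and we choose $\Delta=E^{1/3}$. For (\ref{sum2}) we put $E=(q^{1+1/r}/X)^\ka$ and
again assume that $E\leq1$. Then
\[\sum_{n\leq X}\lfi(n)\lpsi(n)\chi(n)\ll
X^{1+\ep}\bigl(E\Delta^{-5}+\Delta+X^{-2/5}\bigr),\]
and we choose $\Delta=E^{1/6}\geq X^{-1/40}$.

In both cases the sum is $\ll X^{1+\ep}E^{1/6}$. The strict inequality
\[\frac\ka6=\frac{25}{384(r+1)}>\frac1{16(r+1)}\]
allows us to replace $X^\ep$ by $q^\ep$, and Theorem~\ref{ThSums} follows.\qed

\end{document}
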